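\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\vol{\mathrm{vol}}
\def\hvol{\widehat{\mathrm{vol}}}

\title{Four-manifolds with $L^2$ bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cheeger and Naber bounded the $L^2$ norm of the curvature tensor of a noncollapsed 4-manifold in terms of a pointwise bound on its Ricci curvature. We prove a scale invariant form of their theorem: $\|Riem\|_{L^2}$ and the volume growth are bounded in terms of $\|Ric\|_{L^2}$ and the Sobolev constant alone. No equation, pointwise curvature bound or topological hypothesis is needed. In particular, on a complete 4-manifold with a Euclidean Sobolev inequality and $Ric\in L^2$, the Pfaffian form is integrable and the volume density at infinity is quantized. On a closed 4-manifold, a positive lower bound on the Yamabe constant and a lower bound on the total $Q$-curvature control the Weyl energy and the Euler characteristic.
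\end{abstract}

\section{Introduction}

In their solution of the codimension four conjecture \cite{CN}, Cheeger and Naber found that in dimension four the Ricci tensor controls the whole curvature tensor:

\begin{thm}[Cheeger-Naber]\label{CNthm}
If $(M^4,g)$ is complete, $|Ric|\le3$ and $\vol\,B_1(p)\ge v>0$, then $\int_{B_1(p)}|Riem|^2\le C(v)$.
\end{thm}

The conclusion is scale invariant, while the curvature hypothesis is not. It is natural to ask whether an $L^2$ bound on $Ric$ is enough. Comparison geometry extends to $Ric\in L^p$ when $p>\frac n2$ \cite{PW,TZ}, but volume comparison and gradient estimates fail at $p=\frac n2$.

Most results at the critical exponent take a bound on $\|Riem\|_{L^{n/2}}$ as a hypothesis; see \cite{AC,TV,TV2,CQY,CHL,JW}. The Gauss-Bonnet-Chern formula supplies this bound on a closed 4-manifold, but only when the Euler characteristic is already controlled. We know of two results close to our question. Jiang and Wei \cite{JW} treated noncollapsed K\"ahler surfaces with a pointwise lower Ricci bound and an $L^2$ bound on the scalar curvature $R$. Li and Wang \cite{LW} proved that $R\in L^2$ implies $Riem\in L^2$ for complete metrics conformal to a closed 4-manifold with finitely many punctures.

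We answer the question for arbitrary metrics, with noncollapsing expressed by the Sobolev constant. Fix $S>0$, and call an open set $U$ \emph{admissible} if
\begin{equation}\label{sob}
\|f\|_{L^4}^2\le S\|\nabla f\|_{L^2}^2\qquad\text{for all }f\in C_c^\infty(U).
\end{equation}

\begin{thm}\label{main}
Let $(M,g)$ be a complete 4-manifold. If $B_{2r}(p)$ is admissible and $\int_{B_{2r}(p)}|Ric|^2\le\Lambda$, then
$$
\int_{B_r(p)}|Riem|^2\le C(S,\Lambda),\qquad \vol\,B_r(p)\le C(S,\Lambda)r^4 .
$$
\end{thm}

\begin{rem}
No smallness of $\Lambda$ is required. The Sobolev constant cannot be omitted, the exponent $2$ cannot be lowered, and $Ric$ cannot be replaced by its negative part (Section 7). Our constants come from compactness arguments and are not explicit.
\end{rem}

The proof develops the idea of Li and Wang \cite{LW}. They observed that the critical integral disappears when a long annulus is rescaled, so that the limit solves a homogeneous equation. The limit is rigid enough to fix the volume density, and a three circles theorem carries this information through arbitrarily many scales. In their setting the limit is a positive harmonic function and the density is $1$. In ours it is a Ricci-flat orbifold and the density is $1/|\Gamma|$.

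This rigidity replaces the Bishop-Gromov inequality. At the critical exponent the volume ratio is monotone only up to a small error on each dyadic annulus, and these errors need not be summable. However, a slow drift would take the ratio through a value that no Ricci-flat cone has. The errors therefore cannot accumulate.

Theorem \ref{main} has several consequences. The first concerns complete manifolds of finite total Ricci curvature. Write $V_4$ for the volume of the Euclidean unit ball.

\begin{thm}\label{complete}
Let $(M^4,g)$ be complete and satisfy \eqref{sob} with $U=M$. If $Ric\in L^2$, then $Riem\in L^2$, and so the Pfaffian form is integrable. Moreover, there are finite groups $\Gamma_1,\dots,\Gamma_m\subset O(4)$ acting freely on $S^3$ such that
$$
\lim_{r\to\infty}\frac{\vol\,B_r(p)}{V_4r^4}=\sum_{l=1}^m\frac1{|\Gamma_l|}.
$$
\end{thm}

\begin{thm}\label{closed}
Let $(M^4,g)$ be closed and of volume one. Suppose that $\int_M|Ric|^2\le\Lambda$ and $\|f\|_{L^4}^2\le S(\|\nabla f\|_{L^2}^2+\|f\|_{L^2}^2)$ for all $f$. Then
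$$
\int_M|Riem|^2+|\chi(M)|\le C(S,\Lambda).
$$
\end{thm}

Next we turn to conformal geometry. Let $Y$ be the Yamabe constant, $W$ the Weyl tensor, and $Q=-\frac1{12}\Delta R-\frac14|Ric|^2+\frac1{12}R^2$.

\begin{thm}\label{conformal}
If a closed 4-manifold satisfies $Y\ge Y_0>0$ and $\int_MQ\ge-\Lambda$, then
$$
\int_M|W|^2+|\chi(M)|\le C(Y_0,\Lambda).
$$
For each $q>0$, the closed oriented 4-manifolds with $Y>0$ and $\int_MQ\ge q$ satisfy $\int_M|W|^2\le C(q)$ and have finitely many homeomorphism types.
\end{thm}

Chang, Qing and Yang \cite{CQY} proved that Bach-flat 4-manifolds with $Y>0$, $\int Q\ge q$ and bounded Weyl energy have finitely many diffeomorphism types. By Theorem \ref{conformal}, their last hypothesis follows from the others. We can also remove the K\"ahler assumption from the result of Jiang and Wei:

\begin{cor}\label{lower}
The closed 4-manifolds with $Ric\ge-3$, volume at least $v$, diameter at most $d$ and $\int_MR^2\le\Lambda$ satisfy $\int_M|Riem|^2\le C(v,d,\Lambda)$. They have finitely many diffeomorphism types.
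\end{cor}

Section 2 contains a three circles theorem for the curvature tensor and a convergence theory under an a priori bound on $\|Riem\|_{L^2}$. Section 3 adapts the slicing argument of \cite{CN} to orbifolds. We remove the a priori bound in Section 4, when $\|Ric\|_{L^2}$ is small. Section 5 studies the annuli around points where $Ric$ concentrates. The results above are proved in Section 6, and we end with examples.

\section{Preliminaries}

Manifolds are smooth, complete, connected and 4-dimensional. We write $D_r$ for a Euclidean ball, $A_{a,b}(x)=\{a<d(x,\cdot)<b\}$, and
$$
\mu(U)=\int_U|Riem|^2,\qquad \E(U)=\int_U|Ric|^2,\qquad \Theta(x,r)=\frac{\vol\,B_r(x)}{V_4r^4}.
$$
Constants depend only on $S$ unless we say otherwise. Convergence of spaces is pointed measured Gromov-Hausdorff convergence, and we pass to subsequences without relabelling. Every admissible ball satisfies \cite{Ca}
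\begin{equation}\label{noncollapse}
\vol\,B_r(x)\ge vr^4,\qquad v=v(S)>0 .
\end{equation}
We use two elementary facts.

\emph{Covering.} If the balls $B_a(y)$, $y\in B_R(p)$, are admissible and have volume at most $Va^4$, then $C(V,R/a)$ of them cover $B_R(p)$. Indeed, in a maximal $a/10$-separated set each point has at most $CV$ others within distance $a/2$. Following geodesics from $p$, we reach every point of the set in at most $10R/a+2$ such steps.

\emph{Point selection.} Let $a$ be a function that is locally bounded below by positive constants. Given $p$ and $R$, there is $y\in\overline B_{2Ra(p)}(p)$ with $a(y)\le a(p)$ and $a\ge a(y)/2$ on $B_{Ra(y)}(y)$. To find it, move repeatedly to a point violating the last inequality.

\subsection{Three Circles Theorem}
We regard $Riem$ as a section of $\mathcal W=\Lambda^*T^*M\otimes\Lambda^2T^*M$. The use of a refined Kato inequality below goes back to \cite{BKN}.

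\begin{lem}\label{split}
There is $\kappa_0>0$ with the following property. Let $U$ be bounded and admissible, and suppose
\begin{equation}\label{form}
\int|Riem|f^2\le\kappa_0\int|\nabla f|^2\qquad\text{for all }f\in C_c^\infty(U).
\end{equation}
Then there is a smooth section $h$ of $\mathcal W$ over $U$ such that, for every Lipschitz $\zeta$ with compact support in $U$,
$$
\|Riem-h\|_{L^2(U)}^2\le C\E(U),\qquad \int|\nabla(\zeta h)|^2\le2\int|\nabla\zeta|^2|h|^2,
$$
$$
\|\zeta^2h\|_{L^2}\le C\int|\nabla\zeta|^2|h| .
$$
\end{lem}

\begin{proof}
The operator $\mathcal D=d^\nabla+(d^\nabla)^*=\sum c(e_a)\nabla_a$ is a symmetric Dirac operator on $\mathcal W$. It satisfies $\mathcal D^2=\nabla^*\nabla+\mathcal R$ with $|\mathcal R|\le C_0|Riem|$. If $\kappa_0$ is small, \eqref{form} gives $\|\nabla\xi\|_{L^2}^2\le2\|\mathcal D\xi\|_{L^2}^2$ for compactly supported $\xi$.

By the Bianchi identity, $\mathcal D\,Riem$ is a linear expression in $\nabla Ric$ with parallel coefficients. Integration by parts gives
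$$
\Big|\int\langle Riem,\mathcal D\xi\rangle\Big|\le C\E(U)^{1/2}\|\mathcal D\xi\|_{L^2}.
$$
Define $h$ by letting $Riem-h$ be the orthogonal projection of $Riem$ to the closure of $\mathcal D(C_c^\infty)$ in $L^2(U)$. The first estimate follows. Also $\mathcal Dh=0$, so $h$ is smooth, and $\xi=\zeta h$ gives the second estimate.

The equation $\mathcal Dh=0$ implies $|\nabla_1h|^2\le3\sum_{a\ge2}|\nabla_ah|^2$ in every orthonormal frame. Thus $w=(|h|^2+\sigma)^{1/2}$, $\sigma>0$, satisfies $|\nabla w|^2\le\frac34|\nabla h|^2$, and hence
$$
\Delta w\ge\tfrac43|\nabla\sqrt w|^2-C_0|Riem|w .
$$
Multiply by $\zeta^2$, integrate, and use \eqref{form} to absorb the curvature term. We obtain $\int|\nabla(\zeta\sqrt w)|^2\le C\int|\nabla\zeta|^2w$. Now apply \eqref{sob} and let $\sigma\to0$.
\end{proof}

It follows that the two ends of an annulus control its middle, however long the annulus is.

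\begin{thm}\label{three}
For each $V$ there is $\kappa(V)>0$ with the following property. Let $U=A_{a,b}(x)$ be admissible, with $b\ge4a$. Suppose that $\vol\,B_r(x)\le Vr^4$ and $\mu(U\cap A_{r,2r}(x))\le\kappa(V)$ for all $r\le b$. Then
$$
\mu(U)\le C(V)\big(\mu(A_{a,2a}(x))+\mu(A_{b/2,b}(x))+\E(U)\big).
$$
\end{thm}

\begin{proof}
Let $\rho=d(x,\cdot)$ and $f\in C_c^\infty(U)$. The volume bound gives $\int_A\rho^{-2}\le2(V\vol\,A)^{1/2}$ for $A\subset U$. Applying \eqref{sob} to the dyadic truncations of $|f|$, we get
$$
\int\rho^{-2}f^2\le C(V)\sum_{j\in\mathbb Z}4^j\vol\{|f|>2^j\}^{1/2}\le C(V)\int|\nabla f|^2 .
$$
Choose radial $\chi_j$ supported in $A_{2^{j-1},2^{j+1}}(x)$, with $\sum\chi_j^2=1$ and $|\nabla\chi_j|\le C/\rho$. By H\"older's inequality and \eqref{sob},
$$
\int|Riem|f^2\le C\kappa^{1/2}\sum_j\int|\nabla(\chi_jf)|^2\le C(V)\kappa^{1/2}\int|\nabla f|^2 .
$$
So \eqref{form} holds for small $\kappa$. Apply Lemma \ref{split} with a radial $\zeta$ equal to $1$ on $A_{2a,b/2}(x)$ and satisfying $\|\nabla\zeta\|_{L^4}\le C(V)$. Its first and third estimates give the result.
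\end{proof}

\subsection{Regularity}
The \emph{defect} of a metric $g$ on a domain of $\R^4$ is the scale invariant number $\|g-g_{euc}\|_{L^\infty}+\|\partial g\|_{L^4}$. A \emph{chart of radius $r$ at $x$} is a smooth embedding $F:D_r\to M$ such that $F(0)=x$ and $F^*g$ has defect at most $1/100$.

We construct charts from Coulomb coframes. This is the approach of Martino and Rivi\`ere \cite{MR}, who assume that the curvature lies in the smaller Lorentz space $L^{2,1}$. We need two theorems.

\begin{itemize}
\item[(U)] (Uhlenbeck \cite{Uh}) A smooth orthogonal connection over $\overline D_1\subset\R^4$ whose curvature $\Omega$ is small in $L^2$ has a gauge, smooth in $D_1$, in which $d^*\omega=0$ and $\|\omega\|_{W^{1,2}}\le C\|\Omega\|_{L^2}$.
\item[(BB)] (Bourgain-Brezis \cite{BB}) For every 1-form $X\in W^{1,4}(\R^4)$ there is a 1-form $X'$ with $dX'=dX$ and $\|X'\|_{L^\infty}+\|\partial X'\|_{L^4}\le C\|dX\|_{L^4}$.
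\end{itemize}

\begin{lem}\label{chart}
There is $\eta>0$ such that, if $B_r(p)$ is admissible and $\mu(B_r(p))\le\eta$, then there is a chart of radius $\eta r$ at $p$.
\end{lem}

\begin{proof}
\emph{Step 1: improving a chart.} Suppose $g$ has defect at most $1/100$ on $\overline D_1$ and $\lambda=\|Riem\|_{L^2}$ is small. By (U) there is an orthonormal coframe $e^a$ with $\|\nabla e^a\|_{L^4}\le C\lambda$. The Poincar\'e lemma gives a primitive of $de^a$ with $W^{1,4}$ norm at most $C\lambda$. Extend it to $\R^4$ and apply (BB). We obtain functions $f^a$ with
$$
\|df^a-e^a\|_{L^\infty}+\|\partial(df^a-e^a)\|_{L^4}\le C\lambda .
$$
Since $e^a$ is smooth, we can mollify $f$ and keep this estimate on $D_{3/4}$. Normalize $f(0)=0$. Then $f$ is a local diffeomorphism with $|f^*g_{euc}-g|\le C\lambda$ and $\|\nabla^2f\|_{L^4}\le C\lambda$. Lifting radial segments gives a right inverse of $f$ on $D_{1/4}$. The Christoffel symbols in the coordinates $f$ are the components of $-\nabla^2f$. So we have a chart of radius $1/4$ with defect at most $C\lambda$.

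\emph{Step 2: extending a transition map.} Let $K$ be a compact subset of an open set $O\subset\R^4$. Suppose that smooth maps $\phi_i$ satisfy, on compact subsets of $O$,
\begin{equation}\label{trans}
\|\phi_i-id\|_{L^\infty}+\|\partial\phi_i^T\partial\phi_i-I\|_{L^\infty}+\|\partial^2\phi_i\|_{L^4}\to0 .
\end{equation}
We claim that there are diffeomorphisms $\tilde\phi_i$ of $\R^4$ that satisfy \eqref{trans} and equal $\phi_i$ on $K$.

Choose a smooth $\zeta\ge0$ that vanishes on $K$ and equals $1$ outside a compact subset of $O$. With an even mollifier $\varrho$, put
$$
\phi_i'(x)=\int\phi_i(x+\sigma_i\zeta(x)y)\varrho(y)\,dy,\qquad\sigma_i\to0 .
$$
Up to $O(\sigma_i)$, the matrix $\partial\phi_i'(x)$ is an average of $\partial\phi_i$ over a ball. By the Poincar\'e inequality, this average is within $C\|\partial^2\phi_i\|_{L^4}$ of a value of $\partial\phi_i$. Also $\|\partial^2\phi'_i\|_{L^4}\le C(\|\partial^2\phi_i\|_{L^4}+\sigma_i)$ locally. Thus $\phi_i'$ satisfies \eqref{trans}. If $\sigma_i\to0$ slowly, then $\phi_i'\to id$ in $C^2_{loc}$ in the interior of $O\cap\{\zeta=1\}$, and there we cut it off to the identity. The result is a proper local diffeomorphism of $\R^4$, hence a diffeomorphism.

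\emph{Step 3: blowing up.} Suppose the lemma fails for $\eta=1/i$. Apply point selection to the supremum of the radii of charts, and rescale. We get $(M_i,y_i)$ with no chart of radius $2$ at $y_i$. We also get admissible balls $B_{R_i}(y_i)$, $R_i\to\infty$, on which $\mu\to0$ and every point has a chart of radius $1/3$. By Step 1, these points have charts of a fixed radius with defect tending to $0$. Hence $M_i$ converges to a complete flat manifold, which is $\R^4$ by \eqref{noncollapse}.

Call embeddings $F_i:O\to M_i$ of an open set $O\subset\R^4$ \emph{fine} if, on compact subsets, their defects tend to $0$ and they converge to the inclusion of $O$ in the limit. Every point has a neighbourhood with fine embeddings. Let $F_i$ and $F_i'$ be fine on $O$ and $O'$, and let $O_1\Subset O$ and $O_1'\Subset O'$. By the transformation law for Christoffel symbols, $\phi_i=F_i'^{-1}\circ F_i$ satisfies \eqref{trans} on $O\cap O'$. Apply Step 2 with $K=\overline O_1\cap\overline O{}_1'$.

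The maps $F_i$ on $O_1$ and $F_i'\circ\tilde\phi_i$ on $O_1'$ agree on the overlap. Two points with the same image are $o(1)$ apart, so the combined map is injective on any given compact subset of $O_1\cup O_1'$ for large $i$. It is therefore fine after an arbitrarily small shrinking. Finitely many such steps give fine embeddings of $D_3$, and so a chart of radius $2$ at $y_i$. This is a contradiction.
\end{proof}

We decrease $\eta$ so that (U) and \eqref{form} apply in any chart on which $\mu\le\eta$. Put
$$
\ell(y)=\sup\{r:\mu(B_r(y))\le\eta\}.
$$

\subsection{Convergence of Metrics and Distance Functions}
The next lemma is a relative of \cite[Proposition 2.4]{LW}.

\begin{lem}\label{dist}
Let $g_i,g_i'$ be smooth metrics on $D_1$, uniformly equivalent to $g_{euc}$ and bounded in $W^{1,4}$. If $g_i-g_i'\to0$ in $L^1$, then $d_{g_i}-d_{g_i'}\to0$ uniformly near the origin.
\end{lem}

\begin{proof}
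Put $w=|g_i-g_i'|$ and fix small $\epsilon,\sigma$. For large $i$, the mean of $w$ on each $D_\sigma(x)$, $x\in D_{1/2}$, is less than $\epsilon$. If $w(x)>2\epsilon$, the Poincar\'e inequality gives
$$
\epsilon\le C\sum_{j\ge0}\|\partial w\|_{L^4(D_{2^{-j}\sigma}(x))}.
$$
So $\int_{D_r(x)}|\partial w|^4\ge c\epsilon^4r/\sigma$ for some $r\le\sigma$. By Vitali's lemma, $\{w>2\epsilon\}\cap D_{1/2}$ is covered by balls whose radii have sum at most $C\sigma\epsilon^{-4}$. A minimizing geodesic of either metric has length at most $Cr$ inside a ball of radius $r$. Its two lengths therefore differ by at most $C(\epsilon+\sigma\epsilon^{-4})$. Let $\sigma\to0$ and then $\epsilon\to0$.
\end{proof}

\begin{lem}\label{smooth}
Let $g_i$ be smooth metrics on $\overline D_1$ with defect at most $1/100$, $\mu_i(D_1)\le\eta$ and $\E_i(D_1)\to0$. Then a subsequence converges almost everywhere to a metric $g$. Near the origin, $g=u^*\bar g$, where $u$ is bi-Lipschitz and $\bar g$ is smooth and Ricci-flat. In this neighbourhood the distances, the volume measures and the measures $\mu_i$ converge to those of $\bar g$.
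\end{lem}

\begin{proof}
The coframes $e_i$ given by (U) are bounded in $L^\infty\cap W^{1,4}$, and their connection forms $\omega_i$ are bounded in $W^{1,2}$. The sections $h_i$ of Lemma \ref{split} are bounded in $W^{1,2}_{loc}$, since the Christoffel symbols are bounded in $L^4$. Also $Riem_i-h_i\to0$ in $L^2$. So the curvature converges strongly in $L^2_{loc}$ to a limit in $L^4_{loc}$ with zero Ricci contraction. The limits satisfy
$$
de=-\omega\wedge e,\qquad d\omega+\omega\wedge\omega=\Omega\in L^4_{loc},\qquad d^*\omega=0 .
$$
On small balls $\|\omega\|_{L^4}$ is small. Thus $\alpha\mapsto\omega\wedge\alpha$ is a small perturbation of the isomorphism $d+d^*:\dot W^{1,p}(\R^4)\to L^p(\R^4)$, for both $p=2$ and $p=3$. Applying this to a cutoff of $\omega$ gives $\omega\in W^{1,3}_{loc}\subset L^{12}_{loc}$. It follows that $de\in W^{1,3}_{loc}$.

Let $e_\sigma$ be the mollification of $e$. Since $e\in W^{1,4}$, the Poincar\'e inequality shows that $e_\sigma$ is uniformly invertible on $D_{1/2}$ for small $\sigma$. The connection form of $g_\sigma=\sum e_\sigma^a\otimes e_\sigma^a$ is $\mathcal A(e_\sigma)de_\sigma$, where $\mathcal A$ is a smooth algebraic function. We have $e_\sigma\to e$ boundedly and in $W^{1,4}$, and $de_\sigma\to de$ in $W^{1,3}$. Hence these connection forms converge to $\omega$ in $W^{1,3}$. So $Riem(g_\sigma)$ converges in $L^3$, and $Ric(g_\sigma)\to0$ in $L^3$.

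The exponent is now larger than $n/2$. An $L^3$ curvature bound, together with $\vol\,B_r\ge cr^4$ for all small balls, gives harmonic coordinates of a definite radius in which the metric is close to $g_{euc}$ and bounded in $W^{2,3}$; see \cite{An,Ya} and \cite[Section 5]{Pt}. Let $u_\sigma$ be such coordinates, and write $g_\sigma=u_\sigma^*\bar g_\sigma$. The Ricci equation shows that $\bar g_\sigma$ converges strongly in $W^{2,3}_{loc}$ to a smooth Ricci-flat metric $\bar g$.

The maps $u_\sigma$ are uniformly bi-Lipschitz. They solve divergence form equations whose coefficients converge boundedly almost everywhere, so they converge strongly in $W^{1,2}_{loc}$ to a map $u$. Hence $g=u^*\bar g$. The sequences $g_i$ and $g_\sigma$ have the same limiting volume and curvature measures. By Lemma \ref{dist}, they have the same limiting distance.
\end{proof}

We also use the removable singularity theorem \cite[Theorem 5.1]{BKN}; see \cite{TV} for the case of several cones. Suppose a locally compact length space is a smooth Ricci-flat 4-manifold in a punctured neighbourhood of $x$, with finite $\mu$, a Sobolev inequality, and $\vol\,B_r(x)\le Vr^4$. Then a neighbourhood of $x$ is a finite union of smooth Ricci-flat orbifold balls joined at their centres. Their groups act freely on $S^3$. All orbifolds below have singular points of this kind.

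\begin{pro}\label{orb}
Suppose that $B_2(p_i)$ is admissible, $\E_i(B_2(p_i))\to0$, $\mu_i(B_2(p_i))\le E$, and $\Theta(y,r)\le E$ for $y\in B_2(p_i)$ and $r\le2$. Then a subsequence of $B_1(p_i)$ converges to a ball in a Ricci-flat orbifold.
\end{pro}

\begin{proof}
The volume bounds give a limit. The limit of $\mu_i$ has finitely many atoms of mass at least $\eta$. Away from them the limit space is smooth and Ricci-flat, by Lemmas \ref{chart} and \ref{smooth}. It inherits \eqref{sob} and the bounds on volume and on $\mu$. So it remains to show that only one orbifold ball is attached at such an atom $x$. We use harmonic functions, as in the study of ends in \cite{CSZ}.

Suppose that $B_r(x)\setminus\{x\}$ has two components $C_1,C_2$ for a small $r$. Let $x_i\to x$. If $s_i\to0$ slowly, then $A_{s_i,r/2}(x_i)$ is a disjoint union of two open sets, one of which converges to $C_1\cap B_{r/2}(x)$. On that set put $f_i=\min\{1,d(x_i,\cdot)/s_i-1\}$, and put $f_i=0$ on the rest of $B_{r/2}(x_i)$. Then $\int|\nabla f_i|^2\le CEs_i^2$.

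Let $u_i$ be harmonic on this ball with $u_i-f_i\in W_0^{1,2}$. Then $\|\nabla u_i\|_{L^2}\to0$ and $\|u_i-f_i\|_{L^4}\to0$. Since $\Delta|\nabla u_i|\ge-|Ric||\nabla u_i|$ and $\E_i\to0$, two steps of Moser iteration give
$$
\|\nabla u_i\|_{L^8(B_{r/4}(x_i))}\to0 .
$$
Take $a_i,b_i$ converging to points of $C_1,C_2$ at distance $r/100$ from $x$. Morrey's inequality in charts gives $u_i(a_i)\to1$ and $u_i(b_i)\to0$.

Let $\ell'=\min\{\ell,r/100\}$. Divide a minimizing geodesic from $a_i$ to $b_i$ by points $y_j$ with $d(y_j,y_{j+1})=\eta\ell'(y_j)/10$, allowing the last step to be shorter. For each $s$, at most $C(E)$ indices satisfy $s\le\ell'(y_j)<2s$. This is clear for those with $\ell'=r/100$. For the others, the balls $B_{2s}(y_j)$ have bounded overlap and each has $\mu\ge\eta$. Lemma \ref{chart} and Morrey's inequality now give
$$
|u_i(a_i)-u_i(b_i)|\le C\sum_j\ell'(y_j)^{1/2}\|\nabla u_i\|_{L^8(B_{r/4}(x_i))}\to0,
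$$
a contradiction.
\end{proof}

\section{Limits of Ricci-flat orbifolds}

Let $\O$ be the class of complete pointed Ricci-flat 4-orbifolds with isolated singular points that satisfy \eqref{noncollapse} on all balls. Let $\overline\O$ be its closure. These are noncollapsed $RCD(0,4)$ spaces \cite{GKMS,DG}. We recall the facts that we need.

\begin{itemize}
\item[(a)] $\overline\O$ is compact and volume is continuous on it. The ratio $\Theta(x,r)\le1$ is nonincreasing in $r$. If it is constant, the space is a metric cone with vertex $x$. Tangent cones, at a point or at infinity, are metric cones. Those of $\R^k\times C(Y)$ at points off the axis split $\R^{k+1}$ \cite{DG}.
\item[(b)] The Cheng-Yau estimate, the mean value inequality and the weak Harnack inequality hold uniformly, and there are cutoff functions with bounded gradient and Laplacian \cite{Ji,Bj,MN}. If $u$ is harmonic, then $|\nabla u|^2$ is subharmonic. An entire harmonic map to $\R^k$ with orthonormal gradients is the projection to a Euclidean factor \cite{ABS}.
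\item[(c)] Locally bounded harmonic functions on converging spaces subconverge to a harmonic function, locally uniformly and strongly in $W^{1,2}$. Conversely, a harmonic function on the limit is such a limit on smaller balls \cite{AH}.
\item[(d)] There is $\delta_0\in(0,1/2)$ with the following property. If a sequence in $\O$ converges and $\Theta(x,r)\ge1-\delta_0$ in the limit, then the convergence is smooth near $x$. This is Anderson's theorem \cite{An}, since singular points have $\Theta\le1/2$.
\end{itemize}

The next proposition is the orbifold version of a theorem of Cheeger and Naber \cite{CN}. The proof follows their transformation and slicing arguments. We include it because we need the singular case.

\begin{pro}\label{cones}
Every metric cone in $\overline\O$ is $\R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$ and $|\Gamma|\le V_4/v$.
\end{pro}

\begin{proof}
We consider cones $X=\R^k\times C(Y)$ for $k=3,2,1,0$ in turn, and show that $X=\R^4$ when $k\ge1$. Let $(X_i,p_i)\in\O$ converge to $X$, with $p_i$ tending to the vertex. By (a), (d) and the preceding case, the convergence is smooth off the axis. Thus $Y$ is closed and smooth, and $C(Y)$ is Ricci-flat. For $k=0$ this is the assertion. For $k\ge1$ we must exclude a point, a circle of length $\beta<2\pi$, and $\mathbb{RP}^2$.

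Approximate the projection to $\R^k$ by continuous maps on $B_{10}(p_i)$ that are smooth on the regular part. Using the smooth convergence, arrange that they equal the projection near $\{|z|\le1\}\times\{1\}\times Y$. A generic fibre near $z=0$ misses the singular points, and its part inside this tube is a compact manifold with boundary $Y$. This excludes a point and $\mathbb{RP}^2$. From now on $k=2$ and $Y$ is a circle of length $\beta<2\pi$.

\emph{Step 1.} By (c), there are harmonic maps $u_i:B_8(p_i)\to\R^2$ converging to the projection. Put
$$
G=(\langle\nabla u^a,\nabla u^b\rangle),\qquad J=|du^1\wedge du^2|=\sqrt{\det G}.
$$
Then $G_i-I\to0$ in $L^1_{loc}$, and the Bochner formula gives $\nabla^2u_i\to0$ in $L^2_{loc}$. Since $Ric=0$, Kato's inequality gives $\Delta J\ge-C|\nabla^2u|^2$. Testing $\Delta(J_i-1)$ with a cutoff function, we find $\delta_i\to0$ such that the measures $\Delta J_i$ satisfy $|\Delta J_i|(B_5(p_i))\le\delta_i^2$.

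For $x\in B_2(p_i)$, let $s_i(x)$ be the supremum of those $s\le1$ for which
\begin{equation}\label{bad}
s^2|\Delta J_i|(B_s(x))>\delta_i\int_{B_s(x)}J_i,
\end{equation}
with $s_i(x)=0$ if there are none. Then $s_i\to0$ uniformly. Put
$$
T_{x,r}=\Big(\fint_{B_r(x)}G\Big)^{-1/2},\qquad e(x,r)=\fint_{B_r(x)}|T_{x,r}GT_{x,r}-I| .
$$
If $e(x,r)\le\epsilon$ is small, the means of $G$ over $B_s(x)$, $r/2\le s\le r$, agree up to factors $1\pm C\epsilon$. In particular they remain invertible. We claim that
\begin{equation}\label{transform}
\sup\{e_i(x,r):x\in B_2(p_i),\ s_i(x)<r\le1\}\to0 .
\end{equation}

Otherwise, for some small $\epsilon$, there are $x_i$ and $r_i>s_i(x_i)$ such that $e_i(x_i,r_i)=\epsilon$ and $e_i(x_i,r)\le\epsilon$ for $r_i\le r\le1$. Necessarily $r_i\to0$. Rescale $r_i$ to $1$, and replace $u_i$ by
\begin{equation}\label{normalize}
r_i^{-1}T_{x_i,r_i}(u_i-u_i(x_i)).
\end{equation}
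This leaves $e$ and \eqref{bad} unchanged. The new maps have locally bounded gradients, so they converge to an entire harmonic map on a limit space. Denote its quantities by $G,J,e$, and the mean of $G$ over $B_R$ by $G_R$. Then $G_1=I$.

The function $J$ is constant. Indeed, $|\Delta J_i|(B_R)\to0$ for every $R$, because \eqref{bad} fails. If $H_i\ge0$ is the harmonic replacement of $J_i$ on $B_R$, then
$$
\int_{B_R}|\nabla(J_i-H_i)|^2\le\sup_{B_R}J_i\cdot|\Delta J_i|(B_R)\to0 .
$$
So $J$ is a nonnegative entire harmonic function, and the Cheng-Yau estimate applies.

Since $e\le\epsilon$ for $R\ge1$, we have $\det G_R\le2J^2$; in particular $J>0$. The mean value inequality for the subharmonic functions $G(a,a)$, $a\in\R^2$, gives $G_R\ge cI$. Hence $G_R$ is bounded, and then so is $G$. By the weak Harnack inequality, a bounded subharmonic function tends to its essential supremum in the mean over large balls (cf. \cite{Li}). Thus $G$ tends in the mean to a constant matrix $G_\infty\ge G$. Now $\det G_\infty=J^2=\det G$ forces $G\equiv G_\infty$. This contradicts $e=\epsilon$ at radius $1$, and proves \eqref{transform}.

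\emph{Step 2.} If $s_i(x)>0$, choose $s>s_i(x)/2$ satisfying \eqref{bad}. By \eqref{transform}, the map $T_{x,10s}u_i$ is $C$-Lipschitz on $B_{5s}(x)$, and $\det T_{x,10s}^{-1}\le C\fint_{B_s(x)}J_i$. Using \eqref{noncollapse}, we obtain
$$
|u_i(B_{5s}(x))|\le Cs^{-2}\int_{B_s(x)}J_i\le C\delta_i^{-1}|\Delta J_i|(B_s(x)).
$$
By Vitali's lemma, $u_i(\{s_i>0\})$ has measure at most $C\delta_i$. For each fixed $\tau>0$, smooth convergence off the axis bounds $|u_i(B_\tau(p_i))|$ from below. So there are points $q_i$ tending to the vertex such that $s_i=0$ on
$$
\Sigma_i=\{u_i=u_i(q_i)\}\cap\overline B_1(p_i).
$$
By \eqref{transform} and (b), every blow-up at points of $\Sigma_i$ splits $\R^2$, and the maps \eqref{normalize} converge to the projection. In particular $\Sigma_i$ contains no singular point for large $i$.

\emph{Step 3.} Fix $0<\delta<\min\{\delta_0,1-\beta/2\pi\}$, and put $a(x)=\sup\{r:\Theta(x,r)\ge1-\delta\}$. Choose $x_i\in\Sigma_i$ with $a(x_i)\le2\inf_{\Sigma_i}a$. The infimum is positive, and it tends to $0$ because $a(q_i)\to0$. Thus $x_i$ tends to the axis. Since $u_i(x_i)\to0$, it tends to the vertex.

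Rescaling $a(x_i)$ to $1$ gives a limit $\R^2\times Y'$ with $\Theta(x,1)=1-\delta$. The limit of $\Sigma_i$ is a nonempty closed subset of $\{0\}\times Y'$. By (d), the convergence is smooth near each of its points. The implicit function theorem shows that this subset is also open, so it is all of $\{0\}\times Y'$. Thus $\R^2\times Y'$ is smooth and Ricci-flat, hence flat. By \eqref{noncollapse} it is $\R^4$, contrary to $\Theta(x,1)<1$.
\end{proof}

Consequently, in any space of $\overline\O$, both $\Theta(x,0^+)$ and $\Theta(x,\infty)$ belong to $\{1,\frac12,\frac13,\dots\}$. We call the first number the \emph{density} at $x$. Points of density less than $1$ are isolated, since otherwise a tangent cone would be singular away from its vertex.

\section{Balls with small Ricci curvature}

A sequence $(M_i,g_i,p_i)$ is \emph{null} if, for every $R$, the ball $B_R(p_i)$ is admissible for large $i$ and $\E_i(B_R(p_i))\to0$. A \emph{rescaling} of it is a sequence $(M_i,r_i^{-2}g_i,y_i)$, taken along a subsequence, with $r_i$ and $d(p_i,y_i)$ bounded. A null sequence is \emph{good} if every rescaling subconverges to a space in $\overline\O$. Rescalings of good sequences are good. This definition includes no bound on $\mu_i$.

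We first show that the volume ratio cannot drift.

\begin{lem}\label{drift}
Let a good sequence converge to $X$, and let $x\in X$ have density $1/k$.
\begin{itemize}
\item[1)] If $y_i\to x$ and $s_i\to0$, then $\liminf\Theta(y_i,s_i)\ge1/k$.
\item[2)] If $k=1$, then $\liminf\ell(x_i)>0$ whenever $x_i\to x$. Hence Lemmas \ref{chart} and \ref{smooth} apply near $x$.
\end{itemize}
\end{lem}

\begin{proof}
If 1) fails, then $\Theta(y_i,s_i)<\theta$ along a subsequence, for some $\theta\in(\frac1{k+1},\frac1k)$. Choose $r_0$ with $\Theta(x,r_0)>\theta$. Let $t_i<r_0$ be the largest radius with $\Theta(y_i,t_i)=\theta$. Volume convergence gives $t_i\to0$. The limit of the rescaling at $(y_i,t_i)$ satisfies $\Theta(y,1)=\theta$ and $\Theta(y,r)\ge\theta$ for $r\ge1$. By monotonicity $\Theta(y,\infty)=\theta$, which is not a possible value.

If 2) fails, point selection gives $y_i\to x$ with $\ell(y_i)\to0$ and with the following property. After rescaling $\ell(y_i)$ to $1$, we have $\ell\ge1/2$ on balls of radii tending to infinity. By 1) the limit is $\R^4$. Lemmas \ref{chart} and \ref{smooth} then give $\eta=\mu_i(B_1(y_i))\to0$, which is impossible.
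\end{proof}

The following bubble decomposition is modelled on \cite{AC,CN}.

\begin{lem}\label{good}
There is $K=K(S)$ such that every good sequence satisfies
$$
\limsup\mu_i(B_1(p_i))\le K.
$$
\end{lem}

\begin{proof}
Suppose not. Goodness means that, for each $R$, the spaces $(M_i,r^{-2}g_i,y)$ with $r\le R$ and $y\in B_R(p_i)$ approach the compact set $\overline\O$ uniformly. A diagonal choice therefore gives a good sequence with $\mu_i(B_1(p_i))\to\infty$. Along a subsequence, there are points $x_i\to x$ such that $\mu_i(B_r(x_i))\to\infty$ for every $r>0$. Among all such sequences and points, choose one for which the density $1/k$ at $x$ is largest. Lemma \ref{drift} gives $k\ge2$.

Fix $\theta\in(\frac1k,\frac1{k-1})$, and choose $r_0$ so that all other points of $B_{2r_0}(x)$ have density $1$. Let $r_i>0$ be the smallest radius for which $\Theta(y_i,r_i)\le\theta$ at some $y_i\in\overline B_{r_0}(x_i)$. Then $r_i\to0$, and $y_i\to x$ by Lemma \ref{drift}.

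Suppose $s_i\to0$ and $s_i/r_i\to\infty$, and consider a limit of the rescaling at $(y_i,s_i)$. By Lemma \ref{drift}, it satisfies $\Theta(y,r)\ge1/k$ for all $r$. Its density at $y$ cannot be at least $1/(k-1)$, since the same lemma, applied to the rescaled sequence, would contradict $\Theta(y_i,r_i)\le\theta$. Thus $\Theta(y,\cdot)\equiv1/k$, and the limit is a flat cone with vertex $y$. Lemmas \ref{drift} and \ref{smooth} give $\mu_i(A_{s_i,2s_i}(y_i))\to0$.

Goodness also gives $\Theta(y_i,r)\le2$ for $r\le1$ and large $i$. Hence, for a fixed large $L$, Theorem \ref{three} applies to $A_{Lr_i,1/L}(y_i)$ and bounds its $\mu_i$-measure. It follows that $\mu_i(B_{2Lr_i}(y_i))\to\infty$. By the choice of $r_i$, every point in the limit of the rescaling at $(y_i,r_i)$ has density at least $\theta>1/k$. This contradicts the choice of $x$.
\end{proof}

\begin{pro}\label{small}
There is $\epsilon_0>0$ such that, if $B_{2r}(p)$ is admissible and $\E(B_{2r}(p))\le\epsilon_0$, then $\Theta(p,r)+\mu(B_r(p))\le C$.

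If $B_2(p_i)$ is admissible and $\E_i(B_2(p_i))\to0$, then $B_1(p_i)$ subconverges to a ball in a Ricci-flat orbifold. Lemmas \ref{chart} and \ref{smooth} apply near every smooth point of the limit.
\end{pro}

\begin{proof}
Let $a(y)$ be the supremum of the radii $r$ such that $\Theta(y,s)\le2$ and $\mu(B_s(y))\le K+1$ for all $s\le r$. We claim that, for small $\epsilon_0$, we have $a(p)\ge\epsilon_0$ whenever $B_1(p)$ is admissible and $\E(B_1(p))\le\epsilon_0$.

Otherwise, point selection and rescaling give a null sequence with $a(y_i)=1$ and $a\ge1/2$ on balls of radii tending to infinity. By Proposition \ref{orb} and covering, every rescaling of this sequence subconverges to a member of $\O$. So the sequence is good. Therefore
$$
\limsup\Theta(y_i,1)\le1,\qquad\limsup\mu_i(B_1(y_i))\le K.
$$
But $a(y_i)=1$ requires $\Theta(y_i,1)=2$ or $\mu_i(B_1(y_i))=K+1$. This proves the claim, and covering gives the first assertion.

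The convergence now follows from Proposition \ref{orb}. Suppose that $x_i$ tends to a smooth point and $\ell(x_i)\to0$. Choose $s_i\to0$ so slowly that $\ell(x_i)/s_i\to0$ and $(M_i,s_i^{-2}g_i,x_i)\to\R^4$. This sequence is good, again by Proposition \ref{orb}. It contradicts Lemma \ref{drift}.
\end{proof}

\section{Asymptotic properties of annuli}

We now consider an annulus on which $\E$ is small, with no curvature assumption at its centre. The annulus may have many components. It is essential that the required smallness of $\E$ be independent of their number.

Let $B_{e^T}(x)$ be admissible, and put
$$
\rho=d(x,\cdot),\qquad t=\log\rho,\qquad\hat g=\rho^{-2}g,\qquad\vartheta_j=\hvol\{j<t<j+1\}.
$$
Hats refer to $\hat g$. For a flat cone, $\hat g$ is the metric of the cylinder $\R\times S^3/\Gamma$, and $\vartheta_j=2\pi^2/|\Gamma|$. We call $\{j\le t\le j+1\}$ the $j$-th \emph{shell}.

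\begin{pro}\label{neck}
For each $\kappa>0$ there are $\epsilon\in(0,\epsilon_0]$, an integer $L$, and $C$, depending only on $S$ and $\kappa$, with the following property. Suppose $T\ge3L$ and $\E(A_{1,e^T}(x))\le\epsilon$. Put $\bar\vartheta=\max_{0\le j<L}\vartheta_j$. Then
\begin{itemize}
\item[1)] $\vartheta_j\le C\bar\vartheta$ for $0\le j\le T-L$;
\item[2)] at most $C\bar\vartheta$ of the shells with $L\le j\le T-L$ contain a point $y$ with $\mu(\hat B_1(y))>\kappa$.
\end{itemize}
\end{pro}

\begin{proof}
We take $L\ge10^4$ and use only centres $y$ with $L/2\le t(y)\le T-L/2$. By \eqref{noncollapse}, Proposition \ref{small} and the covering argument applied to $\hat g$,
\begin{equation}\label{bg}
c(R)\le\hvol\,\hat B_R(y)\le C(R),\qquad\mu(\hat B_R(y))\le C(R)\qquad(0<R\le L/4).
\end{equation}
We write $\Psi$ for quantities that tend to $0$ as $\epsilon\to0$ and $L\to\infty$, uniformly in $M$ and $T$. For Lipschitz $\phi$ with compact support, set
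$$
\nu(\phi)=\int\langle dt,d\phi\rangle_{\hat g}\,dV_{\hat g}=\int\rho^{-3}\langle\nabla\rho,\nabla\phi\rangle\,dV_g .
$$

\emph{Step 1: the limits.} Consider a sequence with $\epsilon_i\to0$ and $L_i\to\infty$, and with centres $y_i$ as above. Scale so that $\rho(y_i)=1$. By \eqref{bg}, the metrics $\hat g_i$ and the functions $t_i$ subconverge. By Proposition \ref{small}, the limit $g=e^{2t}\hat g$ is a Ricci-flat orbifold.

From each smooth point $z$ of the limit issues a minimizing geodesic of length $\rho(z)$ along which $\rho$ decreases at unit rate. Such a geodesic avoids the singular points. Hence $|\nabla\rho|=1$ almost everywhere. Calabi's barrier argument along these geodesics gives $\Delta\rho\le3/\rho$ in the sense of distributions. The singular points have zero capacity, so the limit functional $\nu$ is a nonnegative measure.

In the charts of Lemma \ref{smooth}, $d\rho_i$ converges weakly and $|\nabla\rho_i|=|\nabla\rho|=1$. The convergence is therefore strong in $L^2$. Thus $\nu_i(\phi_i)\to\nu(\phi)$ whenever $\phi_i\to\phi$ with uniformly bounded Lipschitz constants and supports. By compactness and a partition of unity, we conclude that
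\begin{equation}\label{almost}
\nu(\phi)\ge-\Psi m
\end{equation}
if $0\le\phi\le1$, $|d\phi|_{\hat g}\le10$, and the support of $\phi$ is covered by $m$ unit $\hat g$-balls.

Suppose that $\nu=0$ on $\hat B_{100}(y)$ in the limit. Then $\Delta\rho=3/\rho$ there, so $\rho$ is smooth in the orbifold sense. Since $|\nabla\rho|=1$, the ball has no singular point. The Bochner formula gives $\nabla^2\rho^2=2g$. So $dt$ is parallel for $\hat g$, and its level sets have constant curvature $1$. By Myers' theorem, the component through $y$ has diameter at most $\pi$. Hence $\hat B_{50}(y)$ is a ball in a cylinder $\R\times S^3/\Gamma$, and $g$ is flat there.

\emph{Step 2: collars.} Put $\phi_y=(1-\hat d(y,\cdot)/100)_+$, and fix any sufficiently small $\sigma>0$. By Step 1, there is $\delta>0$ such that the following holds for small $\epsilon$ and large $L$. If $y$ is not in
$$
Z=\{y:\nu(\phi_y)\ge\delta\},
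$$
then $\mu(\hat B_1(y))\le\kappa$, and $\hat B_{50}(y)$ is $\sigma$-close to a ball in a cylinder, with $t-t(y)$ close to the axial coordinate. In particular,
\begin{equation}\label{sep}
\hat B_{50}(y)\cap\{|t-t(y)|\le2\}\subset\hat B_5(y).
\end{equation}

A \emph{collar of level} $j\in\mathbb Z$ is a set $P=\hat B_{20}(y)\cap\{|t-j|<1\}$ with $t(y)=j$ and $\hat d(y,Z)>200$. Let $P^-$ and $P^+$ be its parts below and above level $j$. Both have $\hat g$-volume at least $c$. By \eqref{sep}, collars of the same level coincide or are disjoint. If a collar $P'$ of level $j+1$ meets $P$, then $P'^-=P^+$. The collars thus form chains that do not branch. The function $h_P=(1-|t-j|)1_P$ is 1-Lipschitz, and
$$
\nu(h_P)=\hvol\,P^--\hvol\,P^+ .
$$

\emph{Step 3: no drift along a chain.} We claim that every chain, whatever its length, satisfies
\begin{equation}\label{chain}
\sum_P\nu(h_P)\ge-\Psi .
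\end{equation}
Let $a_0,\dots,a_m$ be the volumes of its successive halves, so that the sum is $a_0-a_m$. By \eqref{almost}, $a_{l+1}\le a_l+\Psi$.

If the claim fails along a sequence, choose $\theta$ strictly between $\lim a_0$ and $\lim a_m$, and not of the form $2\pi^2/k$ with $k\in\mathbb N$. Let $l$ be the first index with $a_l\ge\theta$. Then $l\to\infty$, and $\theta-n\Psi\le a_{l-n}<\theta$ for each fixed $n\ge1$. So $\nu(h_P)\to0$ for the $300$ preceding collars. The sum of their functions $h_P$ equals $1$ on the ball of radius $100$ about the centre of a middle collar. By Step 1 the limit is a cylinder near that centre. Hence $\theta=2\pi^2/|\Gamma|$, a contradiction.

\emph{Step 4: summation.} Fix an integer $b\in[L,T-L]$, and put
$$
\Phi=\sum_{j=L}^b(1-|t-j|)_+,\qquad\vartheta^*=\max_{0\le j\le T-L+500}\vartheta_j .
$$
Then $\nu(\Phi)=\vartheta_{L-1}-\vartheta_b$. Let $y_1,\dots,y_N$ be a maximal $200$-separated subset of $Z\cap\{L+100\le t\le b-100\}$. By \eqref{bg}, the set
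$$
Z'=\{L-1\le t\le b+1,\ \hat d(\cdot,Z)\le210\}
$$
is covered by $C(N+\vartheta^*)$ unit balls. Write
$$
\Phi=\sum_{\alpha=1}^N\phi_{y_\alpha}+\sum_Ph_P+\psi,
$$
where $P$ runs over the collars with levels in $[L,b]$. The balls $\hat B_{100}(y_\alpha)$ are disjoint from one another and from all collars. Thus $0\le\psi\le1$ and $|d\psi|_{\hat g}\le10$. A point at distance more than $210$ from $Z$ lies in a collar of each level $j$ with $|t-j|<1$. So $\psi$ is supported in $Z'$.

The first collar of a maximal chain either has level $L$ or has its lower half in $Z'$. Otherwise, moving its centre one unit towards $x$ would give the centre of a preceding collar. These lower halves are disjoint, so there are at most $C(N+\vartheta^*)$ chains. By \eqref{almost} and \eqref{chain},
\begin{equation}\label{sum}
\vartheta_b+\delta N\le\vartheta_{L-1}+\Psi\,(N+\vartheta^*).
\end{equation}

Following geodesics towards $x$ and using \eqref{bg}, we see that $\vartheta^*\le C\max_{0\le j\le T-L}\vartheta_j$. Choose $\epsilon$ and $L$ so that $\Psi$ is small compared with $\delta$ and $1/C$. If this maximum is attained at some $j\ge L$, take $b=j$ in \eqref{sum} and absorb the last term. In either case we get $\vartheta^*\le C\bar\vartheta$, which proves 1).

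Taking $b=\lfloor T-L\rfloor$ now gives $N\le C\bar\vartheta$. At most $C(N+1)$ of the shells in 2) meet $Z$, and $\bar\vartheta\ge c$ by \eqref{noncollapse}. This proves 2).
\end{proof}

\section{Integral curvature estimates}

\emph{Proof of Theorem \ref{main}.} We may assume $r=1$. We first prove the volume bound. Take $\epsilon,L$ from Proposition \ref{neck} with $\kappa=1$, and argue by induction on an upper bound $\Lambda'$ for $\E(B_2(p))$, in steps of $\epsilon$. Proposition \ref{small} covers $\Lambda'\le\epsilon$.

Suppose $\Lambda'>\epsilon$ and the bound is known for $\Lambda'-\epsilon$. Let $s\le e^{-10L}$ be the largest number such that
$$
\E(B_{2s}(y))\le\Lambda'-\epsilon\qquad\text{for all }y\in\overline B_{3/2}(p).
$$
The induction hypothesis applies to all these balls. If $s=e^{-10L}$, covering finishes the proof. Otherwise equality holds at some $x$, and so
$$
\E(B_2(p)\setminus B_{2s}(x))\le\epsilon.
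$$
If $x\notin B_{5/4}(p)$, Proposition \ref{small} and covering again suffice.

Assume $x\in B_{5/4}(p)$. The ball $B_{2e^Ls}(x)$ is covered by a bounded number of balls of radius $s$. So $\bar\vartheta$ is bounded when we apply Proposition \ref{neck} to $A_{2s,1/2}(x)$, scaled to have inner radius $1$. Part 1) bounds the volume of $B_{r_1}(x)$, where $r_1=e^{-L}/2$. A ball of radius $r_1/10$ centred in $B_1(p)$ either lies in $B_{r_1}(x)$ or has its double disjoint from $B_{2s}(x)$. In the second case Proposition \ref{small} applies. Covering completes the induction.

We now have $V=V(S,\Lambda)$ such that $\vol\,B_r(y)\le Vr^4$ whenever $B_{2r}(y)$ is admissible and has $\E\le\Lambda$. Each shell used above is then covered by $CV$ unit $\hat g$-balls. Choose $\kappa$ with $2CV\kappa\le\kappa(V)$, where $\kappa(V)$ comes from Theorem \ref{three}. Take the corresponding $\epsilon,L$, and repeat the induction for $\mu(B_1(p))$, over $\Lambda'\le\Lambda$.

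Only the bound for $\mu(A_{2e^Ls,r_1}(x))$ needs a new argument. By \eqref{bg}, each shell has $\mu\le CV$. By Proposition \ref{neck}, the number of exceptional shells in 2) is bounded. The remaining shells form a bounded number of annuli, and Theorem \ref{three} bounds $\mu$ on each one that contains at least two shells. Adding these bounds completes the proof. \qed

\medskip
\emph{Proof of Theorem \ref{complete}.} Letting $r\to\infty$ in Theorem \ref{main} gives $Riem\in L^2$ and $\Theta(p,r)\le C$.

Fix a small $\sigma$ in the proof of Proposition \ref{neck}. Apply that proof outside a ball so large that its complement has $\E\le\epsilon$. The bound on $N$ is independent of $T$, so $Z$ is bounded. Outside a compact set, $M$ is therefore a union of infinite chains of collars. Their number is bounded independently of $\sigma$, by the volume estimate.

Each collar is $\sigma$-close to a piece of a cylinder $\R\times S^3/\Gamma$. Only finitely many orders $|\Gamma|$ occur, and consecutive collars share a half. Hence $|\Gamma|$ is constant along each chain. Summing the volumes of the shells, we find that all limit points of $\Theta(p,r)$ are close to one number $\sum1/|\Gamma_l|$, with an error that tends to $0$ with $\sigma$. There are finitely many possible sums, so the result follows. \qed

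\medskip
\emph{Proof of Theorem \ref{closed}.} By H\"older's inequality, open sets of volume at most $(2S)^{-2}$ satisfy \eqref{sob} with constant $2S$. Let $r$ be the largest radius such that all balls of radius $r$ have at most this volume. Equality holds for one such ball. Theorem \ref{main} and covering give $(2S)^{-2}\le C(S,\Lambda)r^4$. By \eqref{noncollapse}, a bounded number of balls of radius $r/2$ cover $M$, and Theorem \ref{main} applies to each. The Gauss-Bonnet-Chern formula bounds $\chi(M)$. \qed

\medskip
\emph{Proof of Theorem \ref{conformal}.} Both $\int Q$ and $\int|W|^2$ are conformally invariant, so we may take $g$ to be a Yamabe minimizer of volume one. Then $R=Y$, $Y^2\le384\pi^2$, and
$$
\|f\|_{L^4}^2\le\frac6Y\|\nabla f\|_{L^2}^2+\|f\|_{L^2}^2,\qquad\int_M|Ric|^2=\frac{Y^2}3-4\int_MQ .
$$
Theorem \ref{closed} gives the first assertion. Since $|Ric|^2\ge R^2/4$, we also have $\int_MQ\le Y^2/48\le8\pi^2$. Thus $Y>0$ and $\int_MQ\ge q$ imply $Y\ge\sqrt{48q}$, and the first assertion applies.

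In this case the conformal class contains a metric of positive Ricci curvature \cite{CGY}, so $\pi_1(M)$ is finite. The bound $\int Q\le8\pi^2$ on the universal cover gives $|\pi_1(M)|\le8\pi^2/q$. Finally, closed oriented 4-manifolds with a given finite fundamental group and a given Euler characteristic have finitely many homeomorphism types \cite{HK}. \qed

\medskip
\emph{Proof of Corollary \ref{lower}.} The bounds on Ricci curvature, volume and diameter control the Sobolev constant \cite{Ga} and bound the volume from above. Since $Ric+3g\ge0$, we have $|Ric+3g|\le R+12$. So Theorem \ref{closed} applies after rescaling. By \cite{JW}, closed $n$-manifolds with a lower Ricci bound, a lower volume bound, and upper bounds on the diameter and on $\|Riem\|_{L^{n/2}}$ have finitely many diffeomorphism types. \qed

\section{Examples}

The following examples show that the hypotheses of Theorem \ref{main} cannot be weakened in the obvious ways.

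\begin{eg}
The Gibbons-Hawking ALE metric with $k$ centres is Ricci-flat and has $\int|Riem|^2=32\pi^2(k-1/k)$. So the constant must depend on $S$, even when $\Lambda=0$. The volume density at infinity is $1/k$.
\end{eg}

\begin{eg}
Fix a metric on $\mathbb{CP}^2\setminus\{pt\}$ that is isometric to $\R^4\setminus D_1$ outside a compact set. In $\R^4$, take $k$ balls of radius $\lambda$ near the origin, with disjoint doubles. Replace each by a scaled copy of this compact set.

The Sobolev constant is bounded independently of $k$ and $\lambda$. To see this, extend a function from the surrounding annuli into the deleted balls, and use the Sobolev-Poincar\'e inequality on each inserted piece. For $p<2$ we have $\int|Ric|^p=Ck\lambda^{4-2p}$, which tends to $0$ with $\lambda$. On the other hand, $\int|Riem|^2=ck$. Thus no exponent below $2$ suffices.
\end{eg}

\begin{eg}
Perelman \cite{Pe} constructed metrics of positive Ricci curvature on connected sums of arbitrarily many copies of $\mathbb{CP}^2$, with bounded diameter and with volume bounded below. Their Sobolev constants are bounded and their Euler characteristics are not. So $Ric$ cannot be replaced by its negative part, and the bound on $\int R^2$ in Corollary \ref{lower} is necessary.
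\end{eg}

\begin{thebibliography}{99}
\bibitem{AH} L. Ambrosio, S. Honda, Local spectral convergence in $RCD^*(K,N)$ spaces, Nonlinear Anal. 177 (2018).
\bibitem{An} M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).
\bibitem{AC} M. Anderson, J. Cheeger, Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded, Geom. Funct. Anal. 1 (1991).
\bibitem{ABS} G. Antonelli, E. Bru\`e, D. Semola, Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces, Anal. Geom. Metr. Spaces 7 (2019).
\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem{Bj} A. Bj\"orn, J. Bj\"orn, Nonlinear potential theory on metric spaces, EMS, 2011.
\bibitem{BB} J. Bourgain, H. Brezis, New estimates for elliptic equations and Hodge type systems, J. Eur. Math. Soc. 9 (2007).
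\bibitem{CSZ} H.-D. Cao, Y. Shen, S. Zhu, The structure of stable minimal hypersurfaces in $\R^{n+1}$, Math. Res. Lett. 4 (1997).
\bibitem{Ca} G. Carron, In\'egalit\'es isop\'erim\'etriques de Faber-Krahn et cons\'equences, S\'emin. Congr. 1, Soc. Math. France, 1996.
\bibitem{CHL} P.-Y. Chan, S. Huang, M.-C. Lee, Manifolds with small curvature concentration, Ann. PDE 10 (2024).
\bibitem{CGY} S.-Y. A. Chang, M. Gursky, P. Yang, An equation of Monge-Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature, Ann. of Math. 155 (2002).
\bibitem{CQY} S.-Y. A. Chang, J. Qing, P. Yang, On a conformal gap and finiteness theorem for a class of four-manifolds, Geom. Funct. Anal. 17 (2007).
\bibitem{CN} J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).
\bibitem{DG} G. De Philippis, N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018).
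\bibitem{GKMS} F. Galaz-Garc\'ia, M. Kell, A. Mondino, G. Sosa, On quotients of spaces with Ricci curvature bounded below, J. Funct. Anal. 275 (2018).
\bibitem{Ga} S. Gallot, In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes, Ast\'erisque 163--164 (1988).
\bibitem{HK} I. Hambleton, M. Kreck, On the classification of topological 4-manifolds with finite fundamental group, Math. Ann. 280 (1988).
\bibitem{Ji} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, J. Funct. Anal. 266 (2014).
\bibitem{JW} W. Jiang, G. Wei, Finite diffeomorphism theorem for manifolds with lower Ricci curvature and bounded energy, arXiv, 2024.
\bibitem{Li} P. Li, Large time behavior of the heat equation on complete manifolds with non-negative Ricci curvature, Ann. of Math. 124 (1986).
\bibitem{LW} Y. Li, Z. Wang, Manifolds for which Huber's Theorem holds, arXiv, 2021.
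\bibitem{MR} D. Martino, T. Rivi\`ere, Construction of harmonic coordinates for weak immersions, arXiv:2510.10601.
\bibitem{MN} A. Mondino, A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, J. Eur. Math. Soc. 21 (2019).
\bibitem{Pe} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, Comparison Geometry, MSRI Publ. 30, 1997.
\bibitem{Pt} P. Petersen, Convergence theorems in Riemannian geometry, Comparison Geometry, MSRI Publ. 30, 1997.
\bibitem{PW} P. Petersen, G. Wei, Relative volume comparison with integral curvature bounds, Geom. Funct. Anal. 7 (1997).
\bibitem{TV} G. Tian, J. Viaclovsky, Moduli spaces of critical Riemannian metrics in dimension four, Adv. Math. 196 (2005).
\bibitem{TV2} G. Tian, J. Viaclovsky, V
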